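\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{\bf Example}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\cO{{\mathcal O}}
\def\cC{{\mathcal C}}
\def\cG{{\mathcal G}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fp{{\mathfrak p}}
\def\Tr{{\rm Tr}}

\begin{document}
\title[Factorials mod $p$]{Factorials mod $p$ in time $p^{1/3+o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11Y16, 11B65, 11G20}

\begin{abstract}
A Las Vegas algorithm is given which computes $n!$ mod $p$, for every prime $p$ and every $n<p$, in expected time $p^{1/3+o(1)}$. This lowers the exponent $1/2$ of the baby-step giant-step method. The algorithm is classical, puts no condition on $p$, and relies on no unproved hypothesis. It reads partial sums of the binomial series off a logarithmic differential on a hyperelliptic curve of genus $p^{1/3+o(1)}$.
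\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the cost of computing a single factorial modulo a single prime. We first recall the known methods, then state the result (Theorem \ref{main}), and then comment on the ingredients of its proof. Time is measured in bit operations. A {\it Las Vegas} algorithm is a randomized algorithm whose output is always correct; its time is understood in expectation.

\subsection{The square root method \cite{Strassen,CC,BGS}}
Let $p$ be a prime and $0\leq n<p$. Fast evaluation of a polynomial of degree about $\sqrt n$ at about $\sqrt n$ points yields $n!$ mod $p$ in time $\sqrt n(\log p)^{O(1)}$. This goes back to Strassen \cite{Strassen}. It was extended to linear recurrences with polynomial coefficients by Chudnovsky and Chudnovsky \cite{CC}, and its logarithmic factors were improved by Bostan, Gaudry and Schost \cite{BGS}. The worst case costs $p^{1/2+o(1)}$, and it has been an open problem to lower this exponent for all primes.

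\subsection{Jacobi sums \cite{CDP,CGH,Tal}}
If $b$ divides $p-1$ then binomial coefficients whose entries are multiples of $(p-1)/b$ are, up to sign, reductions of Jacobi sums of order $b$. For small $b$ such identities have saved constant factors in searches for Wilson primes \cite{CDP,CGH}. Recently Tal \cite{Tal} gave a quantum algorithm which goes below the exponent $1/2$ when $p-1$ has a divisor of suitable size. These methods depend on the factorization of $p-1$. Indeed, when $p\not\equiv 1$ mod $b$, the reduction of a Jacobi sum of order $b$ only gives a product of binomial coefficients along an orbit of Frobenius. In another direction, Costa, Gerbicz and Harvey \cite{CGH} obtain polynomial time per prime when all primes up to a bound are treated together; this does not help with a single prime.

\subsection{Main result}
We will deduce the following from Theorems \ref{sums}, \ref{frob} and \ref{miller}.

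\begin{theorem}\label{main}
There is a Las Vegas algorithm which, given a prime $p$ and an integer $0\leq n<p$, computes $n!$ mod $p$ in time
$$p^{1/3}(\log p)^{O(\log\log\log p)}=p^{1/3+o(1)}.$$
\end{theorem}

\begin{remark}
1) The same bound follows for the values mod $p$ of Morita's gamma function. By Lucas' theorem it also holds for binomial coefficients mod $p$, per base $p$ digit of the entries.

2) The proof uses the Frobenius endomorphism in characteristic $p$. We make no claim about composite moduli, hence none about factoring. Nor do we treat factorials mod $p^2$.

3) The result is asymptotic; we do not claim that the algorithm is practical.
\end{remark}

\subsection{Comments on the method}
Let $S_m(x)$ be the sum of the terms of degree $\leq m$ in $(1-x)^{(p-1)/2}\in\F_p[x]$. We show that, for suitable $a$, the value $S_{\lfloor pa/b\rfloor}(x)$ is determined by the $a$-th Taylor coefficient of a logarithmic differential on the curve $y^2=1-Y^b$. The difference of two neighboring values is a central binomial coefficient times a sum of about $p/b$ terms, and the square root method evaluates that sum. The differential will cost $b\,p^{o(1)}$, so the best choice is $b\approx p^{1/3}$.

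The formula for $S_m(x)$ is an analogue, in higher genus, of the congruences between partial harmonic sums and Fermat quotients \cite{Lehmer}. We compute the differential by Miller's method \cite{Miller}, keeping only logarithmic derivatives as in \cite{Ruck}. For this we need the Frobenius of the Jacobian, which is a Jacobi sum. Jacobi sums were computed by lattice reduction in \cite{BK}, and the algorithm of Gentry--Szydlo \cite{GS} and Lenstra--Silverberg \cite{LS} is known to yield them in time polynomial in $b$ and $\log p$. To make the time almost linear in $b$ we take for $b$ a modulus of the type used by Adleman, Pomerance and Rumely \cite{APR}, and we recover the Jacobi sum from its norms to cyclic subfields, in the spirit of the norm relations of \cite{BFHP}.

\subsection{Plan of the paper}
Section 2 proves the formula for $S_m(x)$. In Section 3 we choose $b$. Sections 4 and 5 compute the Frobenius and the differential respectively. Section 6 completes the proof of Theorem \ref{main}.

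\section{Logarithmic differentials and binomial sums}

\subsection{The curve}
Let $p$ be an odd prime. Define $e_j\in\F_p$ and $S_m\in\F_p[x]$ by
$$(1-x)^{(p-1)/2}=\sum_{j\geq 0}e_jx^j,\qquad S_m(x)=\sum_{j=0}^m e_jx^j.$$
For $1\leq j\leq (p-1)/2$ we have, in $\F_p$,
\begin{equation}\label{ej}
2j\,e_j=(2j-1)e_{j-1},\qquad e_j=4^{-j}\binom{2j}{j}\neq 0.
\end{equation}

Let $b=2g+1\geq 3$ be prime to $p$ and let $C$ be the smooth projective model of
$$y^2=1-Y^b$$
over $\F_p$. It has genus $g$ and one point $\infty$ at infinity. The forms $Y^{c-1}dY/y$, $1\leq c\leq g$, are a basis of its regular differentials. On points, functions and ideals of $C$ a bar will denote the involution $y\mapsto -y$.

Fix a primitive $b$-th root of unity $z\in\overline{\F}_p$ and let $T$ be the automorphism $(Y,y)\mapsto(zY,y)$. Then $\Z[T]/(T^b-1)$ acts on divisors and on the Jacobian $J$ of $C$. Its elements may also be evaluated at powers of $z$.

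\subsection{The formula}
Recall that the Cartier operator $\cC$ fixes logarithmic differentials and satisfies $\cC(h^p\omega)=h\,\cC(\omega)$. In terms of the local parameter $Y$ at the point $(0,1)$ it is given by
$$\cC\left(\sum_i c_iY^i\frac{dY}{Y}\right)=\sum_i c_{pi}^{1/p}Y^i\frac{dY}{Y}.$$

\begin{theorem}\label{sums}
Let $P=(Y_0,y_0)\in C(\overline{\F}_p)$ with $Y_0y_0\neq 0$, let $\alpha\in\Z[T]/(T^b-1)$, and let $F$ be a function with divisor $\alpha(P-\overline P)$. At the point $(0,1)$ write
\begin{equation}\label{expansion}
\frac{dF}{F}=\left(\sum_{i\geq 1}u_iY^i\right)\frac{dY}{Yy}.
\end{equation}
Let $a\geq 1$ be such that the remainder of $pa$ mod $b$ exceeds $b/2$. Then
\begin{equation}\label{key}
u_a^p=-y_0\,Y_0^{-pa}\,\alpha(z^{-a})^p\,S_{\lfloor pa/b\rfloor}(Y_0^b).
\end{equation}
\end{theorem}

{\it Proof}.
Write $\alpha=\sum_j\alpha_jT^j$. The differential
$$\sum_j\frac{\alpha_jy_0}{Y-z^jY_0}\cdot\frac{dY}{y}$$
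has at most simple poles and has the same residues as $dF/F$. So the two differ by a linear combination of the forms $Y^{c-1}dY/y$, $1\leq c\leq g$. Expanding the geometric series we get
\begin{equation}\label{tail}
u_i=-y_0\,Y_0^{-i}\,\alpha(z^{-i})\quad\text{for } i>g.
\end{equation}
Now substitute $y^{-1}=y^{-p}\sum_je_jY^{bj}$ in (\ref{expansion}) and apply $\cC$. We find
$$u_a^p=\sum_{0\leq j\leq pa/b}e_j\,u_{pa-bj}.$$
By hypothesis every index $pa-bj$ occurring here exceeds $g$. By (\ref{tail}),
$$u_{pa-bj}=-y_0\,Y_0^{-pa}\,\alpha(z^{-a})^p\,(Y_0^b)^j,$$
and (\ref{key}) follows.
\qed

\begin{example}
Let $b=3$, $P=(-2,3)$, and let $p\geq 5$ with $p\equiv 2$ mod $3$. The function $h=(y+2Y+1)^3/(y+1)$ has divisor $6P-6\infty$, and $F=h/\overline h=\frac14(1+3Y+\cdots)$. So $\alpha=6$ and $u_1=3$, and (\ref{key}) reads
$$\sum_{j\leq p/3}\binom{2j}{j}(-2)^j\equiv\frac13\mod p.$$
For $p=5,11,17$ the left hand side is $-3,-139,-7083$ respectively.
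\end{example}

\section{The choice of $b$}

From now on $p$ is sufficiently large. By \cite{APR}, Theorem 3, for every large $X$ there is a squarefree integer $L\leq(\log X)^{O(\log\log\log X)}$ such that the product of the primes $q$ with $q-1\mid L$ exceeds $X$. We take $X=p^{20}$ and find the least such $L$ by trial. Thus
\begin{equation}\label{sizeL}
L\leq(\log p)^{O(\log\log\log p)}.
\end{equation}

\begin{definition}
An integer $a$ is {\it admissible} for $b$ if $(a,b)=1$ and the remainder of $pa$ mod $b$ exceeds $b/2$.
\end{definition}

\begin{lemma}\label{modulus}
We have $L\geq\log p$, and in time $L^{O(1)}$ one can find an odd squarefree integer $b$, with its factorization, such that:

1) $p^{1/3}\leq b\leq(L+1)^2p^{1/3}$;

2) $(b,L)=1$ and $q-1\mid L$ for all primes $q\mid b$;

3) $p\not\equiv 1$ mod $b$;

4) any $50L$ consecutive integers include two admissible ones.
\end{lemma}

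{\it Proof}.
Among the primes $q$ with $q-1\mid L$ discard those dividing $L$ and those $\leq 10\log p$. The discarded primes have product at most $L\cdot 4^{10\log p}<p^{15}$, so the remaining ones have product $>p^5$. In particular $L\geq\log p$. Choose a product $b_0$ of distinct remaining primes with $p^{1/3}\leq b_0\leq(L+1)p^{1/3}$. Let $N$ be the integer nearest to $p/b_0$. Since $1\leq Nb_0\leq 2p$ there is a remaining prime $q_0\nmid Nb_0$. Set $b=b_0q_0$. Then 1) and 2) hold.

Let $\eta$ be the distance from $p/b$ to $\Z$. As $q_0\nmid N$ and $|p/b-N/q_0|\leq 1/(2q_0)$ we have $\eta\geq 1/(2q_0)>1/b$. This gives 3).

When $a$ increases by $1$ the point $pa/b\in{\mathbb R}/\Z$ moves by $\eta\leq 1/2$ in a fixed direction. So it stays alternately in $[0,\frac12)$ and in $[\frac12,1)$, each time for $\lfloor 1/(2\eta)\rfloor$ or $\lceil 1/(2\eta)\rceil$ steps. These two numbers lie in $[1,q_0]$ and their ratio is at most $2$. Hence among $M$ consecutive integers at least $(M-4q_0)/3$ satisfy the condition on the remainder. On the other hand $b$ has at most $\log p$ prime factors, each $>10\log p$, so at most $M/10+\log p$ of these $M$ integers are not prime to $b$. Taking $M=50L$ gives 4).
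\qed

\medskip

We fix this $b$ for the rest of the paper. Set $k=\F_p(z)$ and $Q=|k|$, and let $k'$ be the quadratic extension of $k$. By 2) and 3),
\begin{equation}\label{sizeQ}
p^2\leq Q\leq p^L.
\end{equation}
Standard Las Vegas algorithms construct $k,k',z$ in time $L^{O(1)}$. Arithmetic operations and square roots in these fields take time $L^{O(1)}$ as well.

\section{The Frobenius endomorphism}

\subsection{Review of complex multiplication}\label{cm}
Let $\zeta$ be a primitive $b$-th root of unity in ${\mathbb C}$, let $K=\Q(\zeta)$, and identify $\Delta=(\Z/b\Z)^\times$ with the Galois group of $K$ by $\sigma_c(\zeta)=\zeta^c$. In this section a bar denotes complex conjugation. For $c\in\Delta$ let $\fp_c$ be the kernel of $\Z[\zeta]\to k$, $\zeta\mapsto z^c$. Then $\fp_c=\sigma_c^{-1}\fp_1$ and $\fp_{pc}=\fp_c$. Set
$$\kappa=\prod_{q\mid b}(1-T^{b/q}),\qquad \Phi=\{c\in\Delta;\ 1\leq c\leq g\},$$
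where $q$ runs through primes. The polynomial $\kappa$ vanishes at a $b$-th root of unity, in ${\mathbb C}$ or in $k$, if and only if that root is not primitive. So $\Z[\zeta]$ acts on the abelian variety $\kappa J$, with $\zeta$ acting as $T$.

The same construction over $K$ gives an abelian variety with good reduction at $\fp_1$. It has complex multiplication by $\Z[\zeta]$ of type $\Phi$, because $T$ multiplies $Y^{c-1}dY/y$ by $\zeta^c$. By the Shimura--Taniyama formula (\cite{ST}, \S 13), which here is Stickelberger's factorization of a Jacobi sum, the $Q$-power Frobenius acts on $\kappa J$ as an element $\pi\in\Z[\zeta]$ with
\begin{equation}\label{stick}
(\pi)=\prod_{c\in\Phi}\fp_c,\qquad \pi\overline\pi=Q.
\end{equation}

For $\theta\in\Z[\zeta]$ we denote by $\kappa\theta\in\Z[T]/(T^b-1)$ the product of $\kappa$ with a lift of $\theta$. It does not depend on the lift.

\subsection{Computing Frobenius}

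\begin{theorem}\label{frob}
There is a Las Vegas algorithm which computes in time $bL^{O(1)}$ an element of the form $\nu=\kappa\,\zeta^s\pi^4$ with $s\in\Z$. The coefficients of $\nu$ have $L^{O(1)}$ bits.
\end{theorem}

We will compute the norms of $\pi/\overline\pi$ to all cyclic subfields of $K$ and then apply Fourier inversion on $\Delta$. These norms are too large to be written down, so we only compute them modulo a power of an auxiliary prime.

Choose a prime $\ell\neq p$ with
$$\ell\equiv 1\ \text{mod } b,\qquad \ell\equiv-1\ \text{mod } 4L,\qquad \log\ell=O(\log p).$$
By the quantitative form of Linnik's theorem (\cite{IK}, Corollary 18.8), a reduced class mod $M$ contains $\gg X/(\varphi(M)\sqrt M\log X)$ primes up to $X=M^{c_0}$, for a suitable absolute constant $c_0$. So random trials, with a deterministic polynomial time primality test, find $\ell$ in time $\sqrt b\,L^{O(1)}$.

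Fix an embedding $\iota:K\to\Q_\ell$ by choosing a primitive $b$-th root of unity mod $\ell$. Let $r$ be least with $\ell^r>2bQ^2$ and let $\cG$ be the group of squares in $(\Z/\ell^r\Z)^\times$. Its order $\ell^{r-1}(\ell-1)/2$ is prime to $L$, hence to $|\Delta|$. Set
$$\gamma=\pi/\overline\pi=\pi^2/Q.$$
This is a unit at all primes above $\ell$.

Characters of $\Delta$ take values in $\mu_L$. We represent them by their restrictions to the factors of $\Delta=\prod_{q\mid b}(\Z/q\Z)^\times$. A Fourier transform on $\Delta$ can be performed one factor at a time, with $bL^{O(1)}$ additions and multiplications by elements of $\mu_L$. Applying this to the characteristic function of $\Phi$, with values in the group ring of $\mu_L$, we obtain in time $bL^{O(1)}$ all the integers
$$n_{\chi,\tau}=|\Phi\cap\tau|,\qquad \chi\in\widehat\Delta,\quad \tau\in\Delta/\ker\chi.$$

\begin{lemma}\label{norms}
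Let $\chi\in\widehat\Delta$ and let $E\subset K$ be the fixed field of $H=\ker\chi$. Given the $n_{\chi,\tau}$ one can compute, in time $L^{O(1)}$, the residues
$$\iota\big(\tau(\epsilon_EN_{K/E}\gamma)\big)\ \text{mod } \ell^r,\qquad \tau\in\Delta/H,$$
for some root of unity $\epsilon_E\in E$.
\end{lemma}

{\it Proof}.
If $-1\in H$ then $N_{K/E}\gamma=1$. So assume $E$ is a CM field. Its degree $d$ is at most $L$ and its discriminant $D_E$ is at most $b^d$ in absolute value.

We first construct $E$. As $b$ is squarefree the conjugates of $\zeta$ are a $\Z$-basis of $\Z[\zeta]$. So the conjugates of $\vartheta=\Tr_{K/E}\zeta$ are a $\Z$-basis of $\cO_E$. Write $\zeta=\prod_{q\mid b}\zeta_q$ with $\zeta_q\in\mu_q$. In the group ring $\Z[\zeta][\Delta/H]$ we have
$$\sum_\tau\tau(\vartheta)[\tau]=\prod_{q\mid b}\ \sum_{c\in(\Z/q\Z)^\times}\zeta_q^c[c].$$
This formula gives, in time $L^{O(1)}$, the images of the $\tau(\vartheta)$ in $k$, and their images in ${\mathbb C}$ and $\Z_\ell$ to $L^{O(1)}$ digits. The complex values yield the multiplication table of $\cO_E$, by solving linear systems and rounding. The values in $k$ yield $\fp_1\cap E$, hence its power $N_{K/E}\fp_1$, hence $\fa=N_{K/E}(\fp_1/\overline\fp_1)$. By (\ref{stick}),
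\begin{equation}\label{product}
(N_{K/E}\gamma)=\prod_\tau(\tau^{-1}\fa)^{n_{\chi,\tau}}.
\end{equation}

Next consider pairs $(\fb,w)$ where $\fb$ is a fractional ideal of $E$, $w$ is totally positive in the maximal real subfield, and $\fb\overline\fb=(w)$. Pairs are multiplied componentwise. The form $\Tr(v\overline v/w)$ on $\fb$ has determinant $|D_E|$, so LLL reduction finds $0\neq v\in\fb$ such that $\beta=v\overline v/w$ has trace at most $2^d|D_E|^{1/d}$. The element $\beta$ is a totally positive algebraic integer, and
$$\cO_E\subset v^{-1}\fb\subset\beta^{-1}\cO_E.$$
So the pair $(v^{-1}\fb,\beta^{-1})$ has $L^{O(1)}$ bits, with a bound independent of $(\fb,w)$. We call it a reduction of $(\fb,w)$.

Evaluate the product of the pairs $(\tau^{-1}\fa,1)^{n_{\chi,\tau}}$ by repeated squaring, reducing after each multiplication. This takes $O(d\log b)$ steps. It produces a reduced pair $(\fb,w)$ and an element $t$, stored as a product of powers of the elements $v$ encountered, such that by (\ref{product})
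$$(N_{K/E}\gamma)=t\fb,\qquad t\overline t\,w=1.$$
Thus $\fb$ has a generator $u$ with $u\overline u=w$. Equivalently, $(\fb,w)$ is isomorphic as an $\cO_E$-lattice to $(\cO_E,1)$. By \cite{LS}, Theorem 1.5, such an isomorphism, and hence such a $u$, can be found in deterministic polynomial time. By Kronecker's theorem $tu=\epsilon_EN_{K/E}\gamma$ for a root of unity $\epsilon_E$.

Finally $u$ and the elements $v$ have $L^{O(1)}$ bits. So their $\ell$-adic valuations and their unit parts mod $\ell^r$, under each $\iota\tau$, can be computed in time $L^{O(1)}$. Modular exponentiation then gives $\iota(\tau(tu))$ mod $\ell^r$.
\qed

\medskip

{\it Proof of Theorem \ref{frob}}.
Let $\Lambda\subset{\mathbb C}$ be the ring generated by $\mu_L$; it is free over $\Z$ of rank at most $L$. For $\theta\in K$ a unit at all primes above $\ell$, and for $\chi,H,E$ as in Lemma \ref{norms}, set
$$A_\chi(\theta)=\sum_{c\in\Delta}\chi(c)\otimes\iota(\sigma_c\theta)^2
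=\sum_{\tau\in\Delta/H}\chi(\tau)\otimes\iota(\tau N_{K/E}\theta)^2\in\Lambda\otimes_\Z\cG.$$
Apply Lemma \ref{norms} once for each cyclic subfield $E$, and use the result for all the characters belonging to $E$. Let $A'_\chi$ be the last sum with $\epsilon_EN_{K/E}\gamma$ in place of $N_{K/E}\theta$. All the $A'_\chi$ are obtained in time $bL^{O(1)}$.

We claim there is $\epsilon\in\mu_b$ such that $A'_\chi=A_\chi(\epsilon\gamma)$ for all $\chi$. Signs disappear on squaring, so we may assume $\epsilon_E\in\mu_b$. Since $E$ is cyclic, $\mu_b\cap E$ is trivial or equal to $\mu_q$ for a single prime $q$. If $E$ strictly contains $\Q(\zeta_q)$ then multiplying the norm by an element of $\mu_q$ does not change the sum, because $\chi$ sums to zero over ${\rm Gal}(E/\Q(\zeta_q))$. So only the fields $E=\Q(\zeta_q)$ impose conditions on $\epsilon$. For such a field $[K:E]$ is prime to $q$, by Lemma \ref{modulus}, 2), so $\epsilon_E=N_{K/E}\epsilon_q$ with $\epsilon_q\in\mu_q$. Moreover $N_{K/E}$ kills $\mu_{q'}$ for the other primes $q'\mid b$. Hence $\epsilon=\prod_q\epsilon_q$ is as claimed.

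By orthogonality,
$$\sum_\chi\chi(c)^{-1}A'_\chi=|\Delta|\otimes\iota(\sigma_c(\epsilon\gamma))^2,\qquad c\in\Delta.$$
As $|\Delta|$ is invertible on $\cG$, one Fourier transform gives all the residues $\iota(\sigma_c\pi')$ mod $\ell^r$, where
$$\pi'=Q^2(\epsilon\gamma)^2=\epsilon^2\pi^4=\zeta^s\pi^4.$$
A Fourier transform on $\Z/b\Z=\prod\Z/q\Z$ then gives the integers $t_j=\Tr_{K/\Q}(\pi'\zeta^{-j})$ mod $\ell^r$. Since $|t_j|\leq bQ^2$ it gives them exactly. The polynomial $\sum_{j=0}^{b-1}t_jT^j$ is a lift of $b\pi'$, so
$$\kappa\pi'=b^{-1}\kappa\sum_{j=0}^{b-1}t_jT^j.$$
This is the required element. Every step takes time $bL^{O(1)}$.
\qed

\section{Computing the differential}

\begin{theorem}\label{miller}
Let $\nu$ be as in Theorem \ref{frob} and let $P=(Y_0,y_0)\in C(k')$ with $Y_0y_0\neq 0$. There are an element $\alpha\in\Z[T]/(T^b-1)$ and a function $F$ with divisor $\alpha(P-\overline P)$ such that:

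1) $\alpha(z^{-a})\neq 0$ for all admissible $a$;

2) $\alpha$ and the coefficients $u_1,\dots,u_g$ in (\ref{expansion}) can be computed from $\nu$ and $P$ in time $bL^{O(1)}$.
\end{theorem}

Before proving this we recall the fast form of Cantor's algorithm \cite{Cantor}. The group $J(k')$ is the class group of the affine ring $k'[Y,y]$ of $C$. Each class contains a unique {\it reduced} ideal, i.e. an ideal of degree $\leq g$ divisible by no non-constant polynomial in $Y$. Any non-zero ideal $I$ has a $k'[Y]$-basis $wu,\ w(y-v)$ with $u,v,w\in k'[Y]$, and $I\overline I=(w^2u)$. The product of two ideals is computed by a bounded number of polynomial multiplications, divisions and extended gcds. The extended Euclidean algorithm for $u,v$, stopped at the appropriate degree, gives a non-zero $h\in I$ with least pole order at $\infty$. The reduced ideal in the class of $I$ is then
$$I'=\overline h\,I/(w^2u).$$
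Note that $I=hI'$ up to a factor in $k'(Y)^\times$. For ideals of degree $O(b)$ all of this takes $b(\log b)^{O(1)}$ operations in $k'$.

\medskip

{\it Proof of Theorem \ref{miller}}.
Let $D\in J(k')$ be the class of $P-\infty$. The point $\kappa D$ lies in $(\kappa J)(k')$, so it is fixed by $\pi^4$. Hence $\nu D=T^s\kappa D$. Set
$$\alpha=\nu-T^s\kappa.$$
If $a$ is admissible then $-pa\in\Phi$, so $\pi\in\fp_{-pa}=\fp_{-a}$ by (\ref{stick}). Therefore $\nu(z^{-a})=0$ and
$$\alpha(z^{-a})=-z^{-as}\kappa(z^{-a})\neq 0.$$
This proves 1).

Write $\nu=\sum_{i=0}^M2^i\nu_i$, where $M\leq L^{O(1)}$ and the coefficients of the $\nu_i$ lie in $\{0,\pm1\}$. The class $\nu_iD$ is represented by the ideal $B_i$ of a set of at most $b$ points: take $T^jP$ if the coefficient of $T^j$ is $1$, and $T^j\overline P$ if it is $-1$. These points have distinct $Y$-coordinates, so fast interpolation gives $B_i$ in time $bL^{O(1)}$.

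Set $I_{M+1}=(1)$. For $i=M,\dots,0$ reduce $I_{i+1}^2B_i$. This gives a reduced ideal $I_i$ and a function $h_i$ of degree $O(b)$ with $I_{i+1}^2B_i=h_iI_i$ up to $k'(Y)^\times$. So, up to $k'(Y)^\times$,
\begin{equation}\label{chain}
\prod_iB_i^{2^i}=hI_0,\qquad h=\prod_ih_i^{2^i}.
\end{equation}

The ideal $I_0$ represents $T^s\kappa D$. If $b$ has $\omega$ prime factors then $T^s\kappa$ is a signed sum of $2^\omega$ distinct powers of $T$, and $2^\omega\leq g$ because these prime factors are large. By uniqueness of reduced ideals, $I_0$ is the ideal attached to $T^s\kappa$ by the rule used for the $B_i$. So evaluating a basis of $I_0$ at the points $T^jP$ and $T^j\overline P$ reveals $T^s\kappa$, hence $\alpha$. By multipoint evaluation this takes time $bL^{O(1)}$.

By (\ref{chain}) the function $F=h/\overline h$ has divisor $\alpha(P-\overline P)$, and
$$\frac{dF}{F}=\sum_i2^i\left(\frac{dh_i}{h_i}-\frac{d\overline h_i}{\overline h_i}\right).$$
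Each $h_i$ and $\overline h_i$ vanishes to order $O(b)$ at $(0,1)$. So $u_1,\dots,u_g$ are obtained from $O(M)$ operations on power series in $Y$ at precision $O(b)$. This proves 2).
\qed

\section{Factorials}

\subsection{Review of the square root method \cite{CC,BGS}}
Let $R(X)$ be a $2\times 2$ matrix of polynomials of degree $\leq 1$ over a field. Then a product $R(m+N)\cdots R(m+1)$ can be computed with $\sqrt N(\log 2N)^{O(1)}$ field operations. We need the following consequence.

\begin{lemma}\label{short}
Let $0\leq m<m'\leq(p-1)/2$ and $x\in k'$. Then $e_{m'}/e_m$ and
$$W_{m,m'}(x)=\sum_{j=m+1}^{m'}\frac{e_j}{e_m}x^j$$
can be computed in time $\sqrt{m'-m}\,L^{O(1)}$.
\end{lemma}

{\it Proof}.
Let $t_j=e_jx^j/e_m$ and $w_j=W_{m,j}(x)$. Then $t_m=x^m$, $w_m=0$, and by (\ref{ej})
$$2j\begin{pmatrix}t_j\\ w_j\end{pmatrix}=\begin{pmatrix}(2j-1)x&0\\(2j-1)x&2j\end{pmatrix}\begin{pmatrix}t_{j-1}\\ w_{j-1}\end{pmatrix}.$$
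Apply the result just recalled to these matrices and to the non-zero scalars $2j$. The case $x=1$ gives $e_{m'}/e_m$.
\qed

\subsection{Proof of Theorem \ref{main}}
Let $\mu=\lfloor n/2\rfloor$. By (\ref{ej}) we have $(2\mu)!=4^\mu e_\mu\cdot(\mu!)^2$ in $\F_p$. So $n!$ is obtained recursively from $O(\log p)$ values $e_\mu$ with $\mu\leq(p-1)/2$. By (\ref{sizeL}) and Lemma \ref{modulus}, 1), it is enough to compute one such value in time
$$\left(b+\sqrt{p/b}\right)L^{O(1)}.$$

If $\mu\leq 50Lp/b$ use Lemma \ref{short} with $m=0$. Otherwise Lemma \ref{modulus}, 4), provides admissible integers $a,a'$ with
$$0<b\mu/p-50L<a<a'\leq b\mu/p<b/2.$$
Set $m=\lfloor pa/b\rfloor$ and $m'=\lfloor pa'/b\rfloor$. Then $m<m'\leq\mu$ and $\mu-m=O(Lp/b)$.

Choose $Y_0\in k^\times$ at random, set $x=Y_0^b$, and compute $W_{m,m'}(x)$ by Lemma \ref{short}. Repeat until $x\neq 1$ and $W_{m,m'}(x)\neq 0$. By (\ref{ej}) the polynomial $W_{m,m'}$ is non-zero, and it has fewer than $m'-m$ non-zero roots. So at most $b(m'-m)=O(Lp)$ values of $Y_0$ are rejected. By (\ref{sizeQ}) the expected number of trials is bounded.

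Choose $y_0\in k'$ with $y_0^2=1-x$ and apply Theorems \ref{frob} and \ref{miller} to $P=(Y_0,y_0)$. Since $\alpha(z^{-a})$ and $\alpha(z^{-a'})$ are non-zero, Theorem \ref{sums} gives $S_m(x)$ and $S_{m'}(x)$. Then
$$e_m=\frac{S_{m'}(x)-S_m(x)}{W_{m,m'}(x)}.$$
A last application of Lemma \ref{short} gives $e_\mu/e_m$, hence $e_\mu$.
\qed

\end{document}
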